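\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rate}{rate}

\title{Explicit Subspace Design Codes with Symbol Size\\ Linear in the Subspace Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goyal, Guruswami and Hsieh constructed explicit additive codes of rate $R$ that have the subspace design property, with parameter $R+\eps$, for all subspaces of dimension at most $r$. Their alphabet is $\F_q^s$ with $s=\poly(r,1/\eps)\,q^{r^2}$. We obtain the same guarantee with $s=O(r/\eps^3)$, over every finite field and at every block length. The linear dependence on $r$ is optimal. At the cost of a factor $O(1+\log_q(r/\eps))$ in $s$, the construction takes time polynomial in all parameters, including $r$ and $1/\eps$. As a consequence, explicit codes come within $\eps$ of the generalized Singleton bound for list size $L$ over an alphabet of size $2^{O(L/\eps^3)}$. The main tool is a diagonal form of code concatenation that nearly preserves both the rate and the subspace design parameter.
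\end{abstract}

\section{Introduction}

An \emph{additive code} of length $n$ and \emph{symbol size} $s$ is an $\F_q$-subspace $C\subseteq(\F_q^s)^n$. Its rate is $\dim C/(ns)$. We call $C$ an \emph{$(r,\tau)$-design} if every subspace $A\subseteq C$ with $\dim A\le r$ satisfies
\begin{equation}\label{eq:design}
 \frac1n\sum_{i=1}^n\dim\{c\in A: c_i=0\}\le\tau\dim A .
\end{equation}
The notion goes back to Guruswami and Xing \cite{GX}. For $r=1$ it says that the relative distance is at least $1-\tau$, so a code of rate $R$ has $\tau\ge R-1/n$. Designs with $\tau=R+\eps$ have near-optimal list-decoding and list-recovery parameters \cite{CZ,BCDZb}, and they share the local properties of random linear codes \cite{BCDZa}. The problem is to construct them explicitly over small alphabets.

\subsection{Previous results}

Random additive codes achieve $\tau=R+\eps$ with $s=O(r/\eps)$ over every field \cite{BCDZa}. Guruswami and Kopparty \cite{GK} showed that folded Reed--Solomon codes do the same, but these require $q>ns$.

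Goyal, Guruswami and Hsieh \cite{GGH} gave the first explicit construction whose alphabet does not depend on $n$. They used the expander framework of Alon, Edmonds and Luby \cite{AEL} with an inner code found by exhaustive search. Their symbol size is $\poly(r,1/\eps)\,q^{r^2}$, and they asked whether the alphabet can be made smaller. To our knowledge this is the best previous bound for $\tau=R+\eps$ over a fixed field. It is, for example, the bound used in the recent paper \cite{BCC}.

Constructions from function fields have smaller symbols but do not reach $\tau=R+\eps$. Liu \cite{Liu} obtains $s=40r$ with
\[
 \tau=\tfrac1r\log_q\Bigl[1+(q^r-1)\Bigl(R+\tfrac1{q^{20r}-1}\Bigr)\Bigr],
\]
which tends to $1$ as $r$ grows, for each fixed $R>0$. Guo, Raj, Shangguan and Zhang \cite{GRSZ} and Cohen, Doron and Goldgraber \cite{CDG} study the case $s=r$. The latter obtain $\tau=1/q+\gamma$ over every field, at rate $\Omega(\gamma^5/(q^3r))$.

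\subsection{New results}

Throughout, $\F_q$ is given with its arithmetic, real parameters are rational, and polynomial dependence on their bit length is suppressed. To \emph{construct} a code is to output a generator matrix deterministically. The constants in $O(\cdot)$ and $\poly(\cdot)$ are absolute.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power, let $n,r\ge1$ be integers, and let $R,\eps>0$ with $R+\eps<1$. One can construct an $(r,R+\eps)$-design $C\subseteq(\F_q^s)^n$ of rate at least $R$ with either of the following guarantees.
\begin{enumerate}
\item[(a)] $s\le 3000\,r/\eps^3$, in time $\poly(n,r,1/\eps,\log q)+2^{\poly(r/\eps)}$.
\item[(b)] $s=O\bigl(r\eps^{-3}(1+\log_q(r/\eps))\bigr)$, in time $\poly(n,r,1/\eps,\log q)$.
\end{enumerate}
\end{theorem}

Part (a) is explicit in the same sense as \cite{GGH}: the time is polynomial in $n$, and an object of size independent of $n$ is found by search. Part (b) avoids the exponential search, so it remains efficient when $r$ and $1/\eps$ grow with $n$. The table compares the results that achieve $\tau=R+\eps$.

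\begin{center}
\begin{tabular}{llll}
\toprule
Construction & Field & Symbol size $s$ & Explicit\\
\midrule
Random \cite{BCDZa} & any & $O(r/\eps)$ & no\\
Folded Reed--Solomon \cite{GK} & $q>ns$ & $O(r/\eps)$ & for all $r,\eps$\\
Expander-based \cite{GGH} & any & $\poly(r,1/\eps)\,q^{r^2}$ & for fixed $q,r,\eps$\\
Theorem~\ref{thm:main}(a) & any & $O(r/\eps^3)$ & for fixed $r,\eps$\\
Theorem~\ref{thm:main}(b) & any & $O(r\eps^{-3}(1+\log_q(r/\eps)))$ & for all $r,\eps$\\
\bottomrule
\end{tabular}
\end{center}

The dependence on $r$ in (a) is optimal. Indeed, $s=\Omega(r/\eps)$ is necessary for long codes when $r\ge2$ and both $R$ and $1-R-\eps$ are bounded away from $0$ (Proposition~\ref{prop:lower}). We do not close the remaining gap of $O(\eps^{-2})$. Section~\ref{sec:cons} gives the consequences for list decoding and list recovery.

\subsection{The idea and its sources}

Ordinary concatenation multiplies rates and multiplies distances, so it moves a code far from the Singleton bound. We use a variant that does not. Here is the argument for $r=1$.

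Split the coordinates of an outer code into blocks of size $B$. Take an inner code that encodes $B$ outer symbols $y[0],\dots,y[B-1]$ and has the following property: if $y[j]$ is the last nonzero input, then at most about a $j/B$ fraction of the output is zero. Polynomial evaluation has this property.

Now encode $T\gg B$ outer codewords together. For each block form $T+B-1$ inner words, which we call layers. Input $j$ of layer $t$ is symbol $j$ of that block in outer codeword number $t-j$. Stack the layers coordinatewise.

Let $h$ be the index of the first nonzero outer codeword, and suppose that in some block it begins with exactly $b<B$ zeros. In layer $h+b$, input $b$ is nonzero. All later inputs are zero, because they come from earlier codewords. So at most about a $b/B$ fraction of the stacked symbols of this block vanish. This is at most the fraction of zeros of the outer codeword in the block. Averaging over blocks shows that the distance of the outer code is almost preserved.

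Theorem~\ref{thm:concat} extends this argument to subspaces, with a loss that does not depend on $r$. The loss is small enough that the operation can be iterated, starting from a short folded Reed--Solomon code.

Nested inner codes come from the generalized concatenation of Blokh and Zyablov \cite{BZ}. Diagonal layering appears in Foschini's space-time architecture \cite{Fos} and in the staircase construction of universal polar codes by Hassani and Urbanke \cite{HU}. Our algebraic inner codes are analysed with the folded Wronskian of \cite{GK}. Our random inner codes use a variant of the usual union bound for random designs \cite{GK,BCDZa}.

\section{Notation and an elimination lemma}

Fix $\F=\F_q$ and $r\ge1$. We describe a code by its coordinate maps, that is, by a family of linear maps $E=(E_i:V\to\F^s)_{i\in[n]}$. For a subspace $A\subseteq V$ put
\[
 \lambda_E(A)=\frac1n\sum_{i=1}^n\dim(A\cap\ker E_i),
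 \qquad\text{and let}\qquad
 \rate(E)=\frac{\dim V}{ns}.
\]
We call $E$ a \emph{$\tau$-design} if $\lambda_E(A)\le\tau\dim A$ whenever $\dim A\le r$. We allow $V=0$. If $\tau<1$, the case $\dim A=1$ shows that $v\mapsto(E_iv)_i$ is injective. Its image is then an $(r,\tau)$-design in the sense of \eqref{eq:design}, of rate $\rate(E)$. Angle brackets denote linear span.

\begin{lemma}[Elimination]\label{lem:elim}
Let $A$ be a vector space over any field, with ordered basis $v_1,\dots,v_a$. Let $\psi_0,\dots,\psi_{N-1}$ be linear maps defined on $A$. For $v\in A$, let $t(v)$ be the least $t$ with $\psi_t(v)\ne0$, or $\infty$ if there is none. There is a basis $v'_1,\dots,v'_a$ with
\[
 v'_l\in v_l+\spn{v_1,\dots,v_{l-1}}
\]
for which the following hold, where $t_l=t(v'_l)$.
\begin{enumerate}
\item[(i)] For each $0\le t<N$, the vectors $\psi_t(v'_l)$ with $t_l=t$ are linearly independent. Denote their span by $P_t$.
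\item[(ii)] Every subspace $U\subseteq A$ satisfies
\[
 \dim U\le\#\{l:t_l=\infty\}+\sum_{t=0}^{N-1}\dim\bigl(P_t\cap\psi_t(U)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $v'_l$ in $v_l+\spn{v_1,\dots,v_{l-1}}$ so that $t(v'_l)$ is as large as possible. These vectors form a basis.

Suppose that $\sum_{k:\,t_k=t}\alpha_k\psi_t(v'_k)=0$ is a nontrivial relation. Let $l$ be the largest index with $\alpha_l\neq0$, and scale so that $\alpha_l=1$. Then $\sum_{k:\,t_k=t}\alpha_kv'_k$ lies in $v_l+\spn{v_1,\dots,v_{l-1}}$ and is killed by $\psi_0,\dots,\psi_t$. This contradicts the choice of $v'_l$, and proves (i).

For $0\le t\le N$ let $A_t=\spn{v'_l:t_l\ge t}$. By (i), for $t<N$ the map $\psi_t$ sends $A_t$ onto $P_t$ with kernel $A_{t+1}$. Hence
\[
 \dim(U\cap A_t)-\dim(U\cap A_{t+1})=\dim\psi_t(U\cap A_t)\le\dim\bigl(P_t\cap\psi_t(U)\bigr).
\]
Sum over $t$, and use $A_0=A$ and $\dim A_N=\#\{l:t_l=\infty\}$.
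\end{proof}

\begin{corollary}[Stacking]\label{cor:stack}
If $E=(E_i:V\to\F^s)_i$ is a $\tau$-design, then so is $(E_i^{\oplus N}:V^N\to\F^{sN})_i$, and the two have the same rate. Thus the symbol size of a design may be replaced by any multiple of it.
\end{corollary}

\begin{proof}
Let $A\subseteq V^N$ with $\dim A\le r$. Apply Lemma~\ref{lem:elim} to the $N$ projections $\psi_t:A\to V$. Every $t_l$ is finite, so $\sum_t\dim P_t=\dim A$. For $U=A\cap\ker E_i^{\oplus N}$ we have $\psi_t(U)\subseteq\ker E_i$. Averaging (ii) over $i$ gives $\lambda_{E^{\oplus N}}(A)\le\sum_t\lambda_E(P_t)\le\tau\dim A$.
\end{proof}

\section{Diagonal concatenation}

For a nonzero tuple $y=(y[0],\dots,y[B-1])$ of vectors, define its \emph{height} to be
\[
 \hgt(y)=\max\{j:y[j]\ne0\}.
\]

\begin{definition}\label{def:graded}
Let $B\ge2$ and $D,c\ge1$ be integers, and let $W=\F^{cD}$. A \emph{$(B,D,c)$-graded code} is a family of linear maps $I=(I_x:W^B\to\F^{c(B+1)})_{x\in[D]}$ such that
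\begin{equation}\label{eq:graded}
 \lambda_I\bigl(\spn{y_1,\dots,y_a}\bigr)\le\sum_{l=1}^a\frac{\hgt(y_l)+2}{B}
\end{equation}
for all linearly independent $y_1,\dots,y_a\in W^B$ with $a\le r$.
\end{definition}

A graded code has length $D$ and rate $B/(B+1)$. We construct such codes in Section~\ref{sec:inner}.

Let $I$ be a $(B,D,c)$-graded code. Let $O$ be an outer code of length $mB$ and symbol size $cD$, with its coordinates arranged in $m$ blocks:
\[
 O_{u,j}:V\to W\qquad(u\in[m],\ 0\le j<B).
\]
Fix $T\ge1$. The new message space is $V^T$. We write a message as $v=(v[0],\dots,v[T-1])$, and put $v[h]=0$ for all other integers $h$. For $u\in[m]$ and $0\le t\le T+B-2$, define the \emph{layer} $L_{u,t}:V^T\to W^B$ by
\begin{equation}\label{eq:layer}
 L_{u,t}(v)[j]=O_{u,j}\bigl(v[t-j]\bigr)\qquad(0\le j<B).
\end{equation}
The \emph{diagonal concatenation} of $O$ and $I$ is the code $E$ with coordinates
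\[
 E_{u,x}(v)=\bigl(I_x(L_{u,t}(v))\bigr)_{0\le t\le T+B-2}\qquad(u\in[m],\ x\in[D]).
\]
It has length $mD$ and symbol size $c(B+1)(T+B-1)$. Since $\dim V=\rate(O)\cdot mB\cdot cD$,
\begin{equation}\label{eq:rate}
 \rate(E)=\rate(O)\cdot\frac{B}{B+1}\cdot\frac{T}{T+B-1}.
\end{equation}
The factor $D$ in the outer symbol size has disappeared from the new symbol size.

\begin{theorem}\label{thm:concat}
If $O$ is a $\tau$-design, then $E$ is a $(\tau+2/B)$-design.
\end{theorem}

\begin{proof}
Let $A\subseteq V^T$ have dimension $a\le r$.

\medskip\noindent\emph{Step 1: a basis for $A$.}
For $0\le h<T$ put
\[
 G_h=\{v[h]: v\in A,\ v[0]=\dots=v[h-1]=0\}\subseteq V .
\]
These spaces are the successive quotients of a filtration of $A$, so $\sum_h\dim G_h=a$. Lift a basis of each $G_h$ to vectors of $A$ that vanish before position $h$. List the lifts in order of nonincreasing $h$. This gives a basis $v_1,\dots,v_a$ of $A$ and integers $h_1\ge\dots\ge h_a$ such that:
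\begin{enumerate}
\item[(P1)] $v_l[h]=0$ for all $h<h_l$;
\item[(P2)] for each $h$, the vectors $v_l[h]$ with $h_l=h$ form a basis of $G_h$.
\end{enumerate}

\noindent\emph{Step 2: adapting the basis to one block.}
Fix $u\in[m]$. Apply Lemma~\ref{lem:elim} to this basis and the maps $\psi_t=L_{u,t}$, obtaining $v'_l$, $t_l$ and $P_t$. Because $h_1\ge\dots\ge h_a$, the new basis still satisfies (P1) with the same integers $h_l$. It also satisfies (P2), since for each $h$ the vectors listed there undergo a unitriangular change.

By (P1) and \eqref{eq:layer}, we have $t_l\ge h_l$. Define
\[
 b_l=\min(t_l-h_l,\,B)\in\{0,\dots,B\}.
\]

\noindent\emph{Step 3: the inner code.}
For $x\in[D]$, the space $U=A\cap\ker E_{u,x}$ satisfies $L_{u,t}(U)\subseteq\ker I_x$ for all $t$. Averaging Lemma~\ref{lem:elim}(ii) over $x$ gives
\[
 \frac1D\sum_x\dim(A\cap\ker E_{u,x})\le\#\{l:t_l=\infty\}+\sum_t\lambda_I(P_t).
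\]
The space $P_t$ has a basis consisting of the vectors $L_{u,t}(v'_l)$ with $t_l=t$. By (P1), entry $j$ of such a vector is zero when $j>t_l-h_l$. Its height is therefore at most $b_l$. If $t_l=\infty$, then $b_l=B$ and $1\le(b_l+2)/B$. Applying \eqref{eq:graded} to each $P_t$, we get
\begin{equation}\label{eq:inner}
 \frac1D\sum_x\dim(A\cap\ker E_{u,x})\le\sum_{l=1}^a\frac{b_l+2}{B}.
\end{equation}

\noindent\emph{Step 4: the outer code.}
Suppose $0\le j<b_l$. Then $h_l+j\le T+B-2$ and $h_l+j<t_l$, so
\[
 O_{u,j}\bigl(v'_l[h_l]\bigr)=L_{u,h_l+j}(v'_l)[j]=0 .
\]
By (P2), it follows that $\dim(G_h\cap\ker O_{u,j})\ge\#\{l:h_l=h,\ b_l>j\}$. Summing over $h$ and $j$ gives
\begin{equation}\label{eq:outer}
 \sum_{l=1}^ab_l\le\sum_{h=0}^{T-1}\sum_{j=0}^{B-1}\dim(G_h\cap\ker O_{u,j}).
\end{equation}

The spaces $G_h$ do not depend on $u$, and each has dimension at most $r$. Combine \eqref{eq:inner} with \eqref{eq:outer} and average over $u$:
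\[
 \lambda_E(A)\le\frac{2a}{B}+\sum_h\lambda_O(G_h)\le\frac{2a}B+\tau\sum_h\dim G_h=\Bigl(\tau+\frac2B\Bigr)a. \qedhere
\]
\end{proof}

The next lemma lets us reach every block length. Part (a) handles short codes and part (b) handles long ones.

\begin{lemma}\label{lem:step}
Let $0<\tau<1$. The following can be done in time polynomial in the size of the given codes.
\begin{enumerate}
\item[(a)] Given a $(B,n,c)$-graded code, construct a $\tau$-design of length $n$, symbol size $c(B+1)$ and rate at least $\tau-3/B$.
\item[(b)] Suppose $\tau>10/B$ and $n>BD$. Suppose we are given a $(B,D,c)$-graded code, and a $(\tau-3/B)$-design of length $B\lceil n/D\rceil$ and rate at least $\tau-8/B$ whose symbol size divides $cD$. Construct a $\tau$-design of length $n$, symbol size $cB^2(B+1)$ and rate at least $\tau-10/B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $j=\lfloor\tau B\rfloor-1$. If $j\le0$, take the zero code. Otherwise restrict the graded code to the messages with $y[j]=\dots=y[B-1]=0$. Nonzero messages then have height at most $j-1$, so \eqref{eq:graded} gives the design parameter $(j+1)/B\le\tau$. In both cases the rate is at least
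\[
 \frac{j}{B+1}\ge\frac{\tau B-2}{B+1}\ge\tau-\frac3B .
\]

(b) Use Corollary~\ref{cor:stack} to make the outer symbol size equal to $cD$. Form the diagonal concatenation with $m=\lceil n/D\rceil$ and $T=B^2-B+1$, so that there are $B^2$ layers. By Theorem~\ref{thm:concat}, the result is a $(\tau-1/B)$-design of length $mD$ and symbol size $cB^2(B+1)$. By \eqref{eq:rate}, its rate is at least $(\tau-8/B)(1-1/B)^2\ge\tau-10/B$.

Delete $mD-n$ coordinates and keep the message space. The rate does not decrease. Each value $\lambda_E(A)$ grows by a factor of at most $mD/n\le1+D/n\le1+1/B$. Finally, $(\tau-1/B)(1+1/B)\le\tau$.
\end{proof}

\section{Two constructions of graded codes}\label{sec:inner}

\subsection{An algebraic construction}

We need the folded Wronskian bound of \cite{GK} in a form that keeps track of individual degrees. We include the proof. Let $K$ be a field, and fix integers $D\ge1$ and $\sigma\ge r$. For $\gamma\in K^\times$ and $x\in[D]$ put
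\[
 Z_x(\gamma)=\{f\in K[X]: f(\gamma^{(x-1)\sigma+j})=0\text{ for all }0\le j<\sigma\}.
\]

\begin{lemma}[\cite{GK}]\label{lem:wronskian}
Let $\gamma$ have multiplicative order at least $D\sigma$. Let $g_1,\dots,g_b\in K[X]$, with $b\le r$, be $K$-linearly independent polynomials of degree less than $D\sigma$. Let $P$ be their $K$-span. Then
\[
 (\sigma-r+1)\sum_{x=1}^D\dim_K\bigl(P\cap Z_x(\gamma)\bigr)\le\sum_{l=1}^b\deg g_l .
\]
\end{lemma}

\begin{proof}
Assume $b\ge1$, and let $\Phi(X)=\det\bigl(g_l(\gamma^iX)\bigr)_{0\le i<b,\,1\le l\le b}$. Then $\deg\Phi\le\sum_l\deg g_l$. A change of basis of $P$ multiplies $\Phi$ by a nonzero scalar.

Take a basis of monic polynomials with distinct degrees $d_1,\dots,d_b$. The coefficient of $X^{d_1+\dots+d_b}$ in the determinant is then the Vandermonde determinant $\det(\gamma^{id_l})$. It is nonzero because the elements $\gamma^{d_l}$ are distinct. Hence $\Phi\ne0$.

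Now fix $x$, and take a basis of $P$ that extends a basis of $P\cap Z_x(\gamma)$. Let $\alpha=\gamma^{(x-1)\sigma+j}$ with $0\le j\le\sigma-r$. Every column that comes from $P\cap Z_x(\gamma)$ is divisible by $X-\alpha$. So $\alpha$ is a root of $\Phi$ of multiplicity at least $\dim_K(P\cap Z_x(\gamma))$. These points $\alpha$ are distinct as $x$ and $j$ vary, and counting roots proves the lemma.
\end{proof}

We shall use this lemma over an extension of $\F$. The subspaces in \eqref{eq:graded} are only $\F$-linear, so a descent argument is needed.

\begin{lemma}\label{lem:algebraic}
If $q^e>rD(B+1)$, there is a $(B,D,re)$-graded code over $\F$. Given the field $\F_{q^e}$, it can be constructed in time $\poly(B,D,r,e,\log q)$.
\end{lemma}

\begin{proof}
Let $K=\F_{q^e}$ and $\sigma=r(B+1)$. Since $|K^\times|\ge D\sigma$, some $\gamma\in K^\times$ has order at least $D\sigma$. Fewer than $(D\sigma)^2$ elements have smaller order, so such a $\gamma$ is found by testing at most $(D\sigma)^2$ elements.

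Identify $W=\F^{reD}$, as an $\F$-space, with the polynomials over $K$ of degree less than $rD$. For $y\in W^B$ define
\[
 f_y=\sum_{j=0}^{B-1}X^{jrD}\,y[j],\qquad
 I_x(y)=\bigl(f_y(\gamma^{(x-1)\sigma+j})\bigr)_{0\le j<\sigma}\in K^\sigma\cong\F^{re(B+1)}.
\]
The map $y\mapsto f_y$ is injective. For $y\neq0$ we have $\deg f_y<rD(\hgt(y)+1)\le D\sigma$.

Let $y_1,\dots,y_a$ be $\F$-independent, with $a\le r$. Write $f_l=f_{y_l}$, and order them so that $\deg f_1\le\dots\le\deg f_a$. For $f\in K[X]$, let $f^{(t)}$ be obtained by raising each coefficient to the power $q^t$. Define $K$-linear maps
\[
 \psi_t:K^a\to K[X],\qquad\psi_t(z)=\sum_{l}z_lf_l^{(t)}\qquad(0\le t<e).
\]

We claim that these maps have no common nonzero kernel vector. Take an $\F$-basis $\beta_1,\dots,\beta_e$ of $K$, and write $f_l=\sum_i\beta_if_{l,i}$ with $f_{l,i}\in\F[X]$. Then
\[
 \psi_t(z)=\sum_i\beta_i^{q^t}\sum_lz_lf_{l,i}.
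\]
The Moore matrix $(\beta_i^{q^t})_{t,i}$ is invertible. So a common kernel vector satisfies $\sum_lz_lf_{l,i}=0$ for all $i$. This linear system has coefficients in $\F$. It has no nonzero solution over $\F$, by the independence of the $f_l$, and hence it has none over $K$. This proves the claim.

Apply Lemma~\ref{lem:elim} over $K$ to the standard basis of $K^a$. By the claim, every $t_l$ is finite. The polynomial $g_l=\psi_{t_l}(v'_l)$ is a combination of $f_1^{(t_l)},\dots,f_l^{(t_l)}$, so $\deg g_l\le\deg f_l$. The $g_l$ with $t_l=t$ form a $K$-basis of $P_t$.

For $x\in[D]$, let $U_x\subseteq K^a$ be the $K$-span of $\{z\in\F^a:\sum_lz_lf_l\in Z_x(\gamma)\}$. Extending scalars preserves dimension, so
\[
 \dim_KU_x=\dim_\F\bigl(\spn{y_1,\dots,y_a}\cap\ker I_x\bigr).
\]
For $z\in\F^a$ we have $\psi_t(z)=(\sum_lz_lf_l)^{(t)}$. Moreover $f^{(t)}(\alpha^{q^t})=f(\alpha)^{q^t}$ for all $f$ and $\alpha$. Therefore $\psi_t(U_x)\subseteq Z_x(\gamma^{q^t})$. The element $\gamma^{q^t}$ has the same order as $\gamma$. Lemma~\ref{lem:elim}(ii) and Lemma~\ref{lem:wronskian} now give
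\[
 \sum_x\dim_KU_x\le\sum_t\sum_x\dim_K\bigl(P_t\cap Z_x(\gamma^{q^t})\bigr)
 \le\frac{\sum_l\deg g_l}{rB+1}\le\frac DB\sum_l\bigl(\hgt(y_l)+1\bigr).
\]
Dividing by $D$ proves \eqref{eq:graded}.
\end{proof}

\subsection{A random construction}

\begin{lemma}\label{lem:random}
If $c\ge r+1$ and $(c-1)D\ge\log_2(4B)$, there is a $(B,D,c)$-graded code over $\F$. It can be found by exhaustive search in time $q^{\poly(B,D,c)}$.
\end{lemma}

\begin{proof}
Choose the linear maps $I_x$ independently and uniformly. Fix independent $y_1,\dots,y_a$ with $1\le a\le r$. Let $P$ be their span, and put $N_x=\dim(P\cap\ker I_x)$.

The space $P$ contains at most $q^{rk}$ independent $k$-tuples, and $I_x$ kills each with probability $q^{-c(B+1)k}$. Since $c\ge r+1$, we get $\Pr[N_x\ge k]\le q^{-(cB+1)k}$. Hence
\[
 \mathbb{E}\,q^{cBN_x}\le\sum_{k\ge0}q^{-k}\le2 .
\]

Let $H=\sum_l(\hgt(y_l)+1)$. Inequality \eqref{eq:graded} fails exactly when $\sum_xN_x>D(H+a)/B$. By independence and Markov's inequality, this has probability at most $2^Dq^{-cD(H+a)}$.

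There are $B^a$ possible sequences of heights, and at most $q^{cDH}$ tuples have a given sequence. The hypothesis gives $Bq^{-cD}\le2^{-D-2}$. So the probability that \eqref{eq:graded} fails for some tuple is at most
\[
 2^D\sum_{a\ge1}\bigl(Bq^{-cD}\bigr)^a\le\frac12 .
\]
There are $q^{\poly(B,D,c)}$ candidate families, and at most $q^{\poly(B,D,c)}$ tuples to check for each.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

For an integer $B\ge2$, let $e(B)$ be the least $e\in\{1,2,4,8,\dots\}$ with $q^e>30rB^5$. Put
\[
 s(B)=r\,e(B)\,B^2(B+1).
\]
We have $e(B)=O(1+\log_q(rB))$. Since $(30rB^5)^2\ge30r(2B)^5$, we also have
\begin{equation}\label{eq:e}
 e(2B)\in\{e(B),\,2e(B)\}.
\end{equation}
By minimality, either $e(B)=1$ or $q^{e(B)}\le(30rB^5)^2$. In the second case an irreducible polynomial of degree $e(B)$ over $\F$ can be found by enumeration in time $\poly(r,B)$. So the field $\F_{q^{e(B)}}$ is always available in polynomial time.

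\begin{proposition}\label{prop:rec}
For all $n\ge1$, $B\ge2$ and $0<\tau<1$, one can construct a $\tau$-design of length $n$, symbol size $s(B)$ and rate at least $\tau-10/B$, in time $\poly(n,r,B,\log q)$.
\end{proposition}

\begin{proof}
We use induction on $n$, for all $B$ and $\tau$ at once. If $\tau\le10/B$, take the zero code. Otherwise put
\[
 e=e(B),\qquad c=re,\qquad D=8B^2(2B+1).
\]
Since $B\ge2$, we have $r\cdot BD\cdot(B+1)\le30rB^5<q^e$. So Lemma~\ref{lem:algebraic} supplies a $(B,D',c)$-graded code for every $D'\le BD$.

If $n\le BD$, apply Lemma~\ref{lem:step}(a) to a $(B,n,c)$-graded code. Then stack $B^2$ copies of the result, by Corollary~\ref{cor:stack}, to reach symbol size $s(B)$.

If $n>BD$, let $n'=B\lceil n/D\rceil$. Then $n'\le2nB/D\le n/2$. Apply the induction hypothesis with parameters $(n',\,2B,\,\tau-3/B)$. It gives a $(\tau-3/B)$-design of length $n'$ and rate at least
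\[
 \tau-\frac3B-\frac{10}{2B}=\tau-\frac8B .
\]
Its symbol size is $s(2B)=4r\,e(2B)B^2(2B+1)$. By \eqref{eq:e}, this divides $cD=8reB^2(2B+1)$. Lemma~\ref{lem:step}(b) now gives the required design, of symbol size $cB^2(B+1)=s(B)$.

Each call makes at most one recursive call. At depth $i$ the length is at most $n/2^i$. So the depth is at most $\log_2n$, and the parameter $2^iB$ never exceeds $nB$. Each call therefore takes time $\poly(n,r,B,\log q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\tau=R+\eps$ and $B=\lceil10/\eps\rceil$. Then $\tau-10/B\ge R>0$. Part (b) is Proposition~\ref{prop:rec}.

For part (a), first suppose $q>30rB^5$. Then $e(B)=1$, and Proposition~\ref{prop:rec} already gives symbol size $rB^2(B+1)$.

Now suppose $q\le30rB^5$. Put $D=2e(2B)B^2(2B+1)$, so that $2rD=s(2B)$. There are two cases.
\begin{itemize}
\item If $n>BD$, take a $(B,D,2r)$-graded code from Lemma~\ref{lem:random}. The lemma applies because $D\ge4B$. Take the outer code from Proposition~\ref{prop:rec} with parameters $(B\lceil n/D\rceil,\,2B,\,\tau-3/B)$. Then apply Lemma~\ref{lem:step}(b).
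\item If $n\le BD$, take a $(B,n,2rB^2)$-graded code from Lemma~\ref{lem:random}. The lemma applies because $2B^2-1\ge\log_2(4B)$. Then apply Lemma~\ref{lem:step}(a).
\end{itemize}
Both cases give a $\tau$-design of length $n$, rate at least $R$ and symbol size $2rB^2(B+1)$. Here $q$ and all parameters of the graded code are at most $\poly(r/\eps)$. So the exhaustive search takes time $2^{\poly(r/\eps)}$.

Finally, $B\le11/\eps$ and $B+1\le12/\eps$, so $2rB^2(B+1)\le2904\,r/\eps^3$.
\end{proof}

\section{A lower bound}

The following elementary bound shows how close Theorem~\ref{thm:main} is to optimal. We include it only for comparison. A related bound over algebraically closed fields is proved in \cite{BCDZa}.

\begin{proposition}\label{prop:lower}
Let $R,\eps>0$ and $\tau=R+\eps<1$. Every $(r,\tau)$-design of rate at least $R$ and length $n\ge2r/\min(R,\eps)$ has symbol size
\[
 s\ge\frac{R(1-\tau)^2(r-1)}{8\eps}.
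\]
\end{proposition}

\begin{proof}
Let $E=(E_i:V\to\F^s)_i$ be the design, and put $R'=R-r/(ns)$. Then $R'\ge R/2$ and $\dim V\ge nsR'+r$. We build subspaces $0=A_0\subset A_1\subset\dots\subset A_r$ with $\dim A_j=j$.

Suppose $A_j$ is given, with $j<r$. The numbers $d_i=\dim E_i(A_j)$ are at most $s$, and their average is at least $(1-\tau)j$. In particular, $x_j=(1-\tau)^2j/s$ satisfies $x_j\le1-\tau$. Put $N_j=\lfloor nR'(1+x_j)\rfloor$. Then $N_j\le n\tau(2-\tau)\le n$.

Let $S$ consist of $N_j$ coordinates with the largest values $d_i$. The conditions $E_i(v)\in E_i(A_j)$ for $i\in S$ define a subspace of $V$ of codimension at most
\[
 \sum_{i\in S}(s-d_i)\le N_js(1-x_j)\le nsR'\le\dim V-r .
\]
This subspace has dimension at least $r>j$, so it contains some $v\notin A_j$. Put $A_{j+1}=A_j+\spn v$. For $i\in S$ the image under $E_i$ is unchanged, so the intersection with $\ker E_i$ gains a dimension. Thus $\lambda_E(A_{j+1})\ge\lambda_E(A_j)+N_j/n$.

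Sum over $j$ and divide by $r$:
\[
 R+\eps\ge\frac{\lambda_E(A_r)}r\ge R'+\frac{R'(1-\tau)^2(r-1)}{2s}-\frac1n .
\]
The claim follows from $R-R'+1/n\le2r/n\le\eps$ and $R'\ge R/2$.
\end{proof}

\section{Consequences}\label{sec:cons}

Let $\Delta$ denote relative Hamming distance. We use two known facts about an $(r,\tau)$-design $C\subseteq\Sigma^n$, in the form quoted in \cite[Section 2.3]{GGH}.
\begin{enumerate}
\item[(F1)] \cite{CZ} For any $y\in\Sigma^n$ and any distinct $c_0,\dots,c_r\in C$, we have $\sum_{i=0}^r\Delta(y,c_i)\ge r(1-\tau)$.
\item[(F2)] \cite{BCDZb} Let $0<\eta<1-\tau$ and $r\ge\lceil\ell/\eta\rceil$. For any sets $S_1,\dots,S_n\subseteq\Sigma$ of size $\ell$, at most $(\ell/(\tau+\eta))^{(\tau+\eta)/\eta}$ codewords $c$ satisfy $c_i\in S_i$ for more than $(\tau+\eta)n$ indices $i$.
\end{enumerate}

\begin{corollary}\label{cor:apps}
Fix $R,\eps>0$ with $R+\eps<1$, and integers $L,\ell\ge1$. For each item below and every $n$, one can construct in time $\poly(n)$ an $\F_2$-additive code of length $n$ and rate at least $R$ with the stated properties.
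\begin{enumerate}
\item[(i)] The alphabet has size $2^{O(L/\eps^3)}$. Any $L+1$ distinct codewords have average distance at least $\frac{L}{L+1}(1-R-\eps)$ from every word.
\item[(ii)] The alphabet has size $2^{O(1/\eps^4)}$. Every Hamming ball of relative radius $1-R-\eps$ contains at most $\lceil2/\eps\rceil$ codewords.
\item[(iii)] The alphabet has size $2^{O(\ell/\eps^4)}$. For any sets $S_1,\dots,S_n$ of size $\ell$, at most $(\ell/(R+\eps))^{2R/\eps+2}$ codewords $c$ satisfy $c_i\in S_i$ for more than $(R+\eps)n$ indices $i$.
\end{enumerate}
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:main}(a) with $q=2$. For (i), take $r=L$ and apply (F1). For (ii), apply (i) with $L=\lceil2/\eps\rceil$ and with $\eps/2$ in place of $\eps$, and note that $\frac L{L+1}(1-R-\eps/2)>1-R-\eps$. For (iii), take $r=\lceil2\ell/\eps\rceil$ and $\tau=R+\eps/2$, and apply (F2) with $\eta=\eps/2$.
\end{proof}

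For the guarantee in (i), the explicit constant-alphabet codes of \cite{JMST,GGH} have alphabet bounds that are at least doubly exponential in $L$. For list size $(\ell/(R+\eps))^{O(R/\eps+1)}$, as in (iii), the alphabet in \cite{GGH} has size $\exp(\exp(O(\ell^2/\eps^2)))$. The improvement in (iii) concerns additive codes: the non-additive codes of \cite{BCC} achieve list size $\poly(\ell/\eps)$ over an alphabet of size $(\ell/\eps)^{O(\ell/\eps^2)}$.

Using Theorem~\ref{thm:main}(b) instead makes the construction time polynomial in $L$, $\ell$ and $1/\eps$ as well. This costs one logarithmic factor in the exponent of each alphabet size.

Two questions remain open. The first is whether an explicit construction can reach $s=O(r/\eps)$ over a fixed field. The second is whether the logarithmic factor in Theorem~\ref{thm:main}(b) can be removed while keeping the running time polynomial in $r$.

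\begin{thebibliography}{99}
\small

\bibitem{AEL} N.~Alon, J.~Edmonds and M.~Luby. Linear time erasure codes with nearly optimal recovery. In \emph{FOCS}, 1995.

\bibitem{BZ} E.~L.~Blokh and V.~V.~Zyablov. Coding of generalized concatenated codes. \emph{Problems of Information Transmission} 10(3), 1974.

\bibitem{BCC} J.~Brakensiek, Y.~Chen, M.~Cheraghchi, R.~Goyal, V.~Guruswami, A.~Putterman and Z.~Zhang. Explicit subspace evasive sets via subspace designs. arXiv:2611.14909, 2026.

\bibitem{BCDZa} J.~Brakensiek, Y.~Chen, M.~Dhar and Z.~Zhang. From random to explicit via subspace designs with applications to local properties and matroids. arXiv:2510.13777, 2025.

\bibitem{BCDZb} J.~Brakensiek, Y.~Chen, M.~Dhar and Z.~Zhang. Combinatorial bounds for list recovery via discrete Brascamp--Lieb inequalities. arXiv:2510.13775, 2025.

\bibitem{CZ} Y.~Chen and Z.~Zhang. Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. In \emph{STOC}, 2025.

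\bibitem{CDG} G.~Cohen, D.~Doron and N.~Goldgraber. Algebraic-geometric Parvaresh--Vardy subspace designs and rank condensers. arXiv:2609.32834, 2026.

\bibitem{Fos} G.~J.~Foschini. Layered space-time architecture for wireless communication in a fading environment when using multi-element antennas. \emph{Bell Labs Technical Journal} 1(2), 1996.

\bibitem{GGH} R.~Goyal, V.~Guruswami and J.-T.~Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218, 2026.

\bibitem{GRSZ} Z.~Guo, R.~Raj, C.~Shangguan and Z.~Zhang. Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets. arXiv:2604.13431, 2026.

\bibitem{GK} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica} 36(2), 2016.

\bibitem{GX} V.~Guruswami and C.~Xing. List decoding Reed--Solomon, algebraic-geometric, and Gabidulin subcodes up to the Singleton bound. In \emph{STOC}, 2013.

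\bibitem{HU} S.~H.~Hassani and R.~Urbanke. Universal polar codes. In \emph{ISIT}, 2014.

\bibitem{JMST} F.~G.~Jeronimo, T.~Mittal, S.~Srivastava and M.~Tulsiani. Explicit codes approaching generalized Singleton bound using expanders. arXiv:2502.07308, 2025.

\bibitem{Liu} S.~Liu. Efficient construction of subspace design codes over constant alphabet. arXiv:2610.19691, 2026.

\end{thebibliography}

\end{document}
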